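\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Sing}{SS}
\DeclareMathOperator{\SV}{SV}

\title{Strong Sequences and Identity Testing for\\ Depth-4 Circuits of Bounded Bottom Support}
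\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time black-box identity test for depth-4 circuits of bounded top fan-in and bounded bottom support, with no restriction on the bottom degree. Let $\K$ have characteristic $0$, and let
$$C=\sum_{i=1}^k\prod_j F_{ij}\in\K[x_1,\dots,x_n],$$
where each monomial of each $F_{ij}$ involves at most $\delta$ variables. We show that if $C\neq0$, then $C$ stays nonzero under the Shpilka--Volkovich generator with $m(k,\delta)$ pairs of seeds. The number $m(k,\delta)$ does not depend on $n$, on the degrees, or on the number of factors.

The case $\delta=2$, where the factors are sums of bivariate polynomials, answers a question of Dutta, Dwivedi and Saxena in characteristic $0$. The proof carries the strong algebras and general quotients of Oliveira and Sengupta over to polynomials of unbounded degree, and combines them with residues of logarithmic forms.
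\end{abstract}

\tableofcontents

\section{Introduction}

In 1980, Heintz and Schnorr \cite{HS80} proved that polynomials with small algebraic circuits have small \emph{hitting sets}: sets of points on which no nonzero polynomial of the class vanishes identically. Constructing such sets explicitly is the black-box Polynomial Identity Testing (PIT) problem. Circuits of depth $4$ already capture most of its difficulty \cite{AV08}.

Much work has therefore gone into depth-4 circuits of bounded top fan-in, which compute sums of a few products of sparse polynomials. Polynomial-size hitting sets are known when the factors are linear \cite{DS07,KS09,SS12}, and in several cases when they have bounded degree \cite{PS21,GOS25,GOSSS26}. The arguments for non-linear factors use the degree bound throughout, through B\'ezout's theorem and Stillman uniformity. A monomial of degree $\delta$ involves at most $\delta$ variables, so one may ask which of these two restrictions is doing the work:

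\begin{center}
Is identity testing easy as soon as few variables interact, whatever the degree?
\end{center}

We show that it is. Throughout, $\K$ is a field of characteristic $0$.

\begin{definition}[Width and bottom support]
The \emph{width} $\wid(F)$ of a polynomial $F$ is the largest number of distinct variables in one of its monomials. A depth-4 circuit of top fan-in $k$ and \emph{bottom support} $\delta$ is an expression $\sum_{i=1}^k\prod_jF_{ij}$ with $\wid(F_{ij})\le\delta$ for all $i,j$.
\end{definition}

Polynomials of width $1$ are sums of univariates, and those of width $2$ are sums of bivariates. Our main result is the following.

\begin{theorem}[Hitting sets for bounded bottom support]\label{thm:pit}
There is a function $m:\N^2\to\N$ with the following property. The $n$-variate polynomials over $\K$ of degree at most $\Delta$ that have depth-4 circuits of top fan-in $k$ and bottom support $\delta$ have a hitting set in $\Q^n$ of size $(n\Delta+1)^{2m(k,\delta)}$. For fixed $k$ and $\delta$, it can be constructed in time polynomial in $n$ and $\Delta$.
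\end{theorem}

The proof allows more general factors and a more general top gate.

\begin{definition}[Bounded polynomials]
A polynomial is \emph{$w$-bounded} if it equals $R(G_1,\dots,G_w)$, where $\wid(G_i)\le w$ for all $i$ and $R$ is an arbitrary polynomial.
\end{definition}

\begin{corollary}[Bounded algebraic rank]\label{cor:rank}
The same set hits every nonzero polynomial $C(T_1,\dots,T_s)$ of degree at most $\Delta$, where $C$ is arbitrary, each $T_i$ is a product of $\delta$-bounded polynomials, and $\trdeg_\K\{T_1,\dots,T_s\}\le k$.
\end{corollary}

The function $m$ comes from a recursion of Ackermann type, and we make no attempt to optimize it. The proof needs characteristic $0$.

\subsection{Depth-4 PIT and the question of Dutta, Dwivedi and Saxena}

Dutta, Dwivedi and Saxena \cite{DDS21} treated two kinds of factors, for bounded top fan-in. For factors of bounded degree they obtained quasi-polynomial hitting sets. For sums of univariates they obtained a polynomial-time white-box test, and hitting sets of size $s^{O(k\log\log s)}$ for circuits of size $s$. They asked for an efficient test for the next class, in which the factors are sums of bivariates.

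Both of their tests reduce to sums of powers of the factors, and we know of no quasi-polynomial hitting set for sums of powers of width-$2$ polynomials of unbounded degree. For general $k$ and $\delta\ge2$, the best earlier bound we know is the subexponential one that holds for all constant-depth circuits \cite{LST21}. Theorem~\ref{thm:pit} gives a polynomial bound for every $k$ and $\delta$, and it includes both classes of \cite{DDS21}.

\subsection{Main technical results \& overview of proofs}

Oliveira and Sengupta \cite{OS24} bound radical Sylvester--Gallai configurations by an induction with two ingredients. A few polynomials are placed in an algebra generated by \emph{strong} forms, which behave like variables. The strong forms are then set to general values, which gives a smaller problem over a ring that still resembles a polynomial ring. We follow this plan, with different notions of strength and of progress.

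\subsubsection*{I. Main technical theorem}

Let $\SV_m$ be the Shpilka--Volkovich generator with $m$ pairs of seeds, recalled in Section~\ref{sec:gen}. We prove that it preserves algebraic independence of products.

\begin{theorem}[Faithfulness]\label{thm:faithful}
For all $k,\delta$ there is $m$, independent of $\K$ and $n$, such that the following holds. If $T_1,\dots,T_k\in\K[x_1,\dots,x_n]$ are algebraically independent products of $\delta$-bounded polynomials, then $T_1\circ\SV_m,\dots,T_k\circ\SV_m$ are algebraically independent.
\end{theorem}

Independence means that $\omega=\dlog T_1\wedge\dots\wedge\dlog T_k$ is nonzero. So we look for a point in the closure of the image of the generator at which $\omega$ does not vanish.

\subsubsection*{II. Strength without a degree bound}

The usual notion of strength does not suit our setting. For example, $\sum_{e=1}^Dx_1^ex_2^{D-e}$ has arbitrarily many terms but involves only two variables, and $\sum_ix_i^D$ should count as linear. We measure a polynomial of width $e$ by its tensor of mixed derivatives in $e$ distinct variables. If this tensor is degenerate, then, once a few variables are treated as scalars, the polynomial can be written in terms of a few polynomials of smaller width. Iterating gives a strengthening lemma with bounds that depend only on width.

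\subsubsection*{III. Our inductive approach}

We induct on the degree of the differential form.
\begin{itemize}
\item \emph{Residue.} Choose a pole $P$ of $\omega$. The residue along $P$ is a nonzero form of smaller degree.
\item \emph{General quotient.} Strengthen the equations of $P$ and set the strong polynomials to their general values on $P$. This replaces $P$ by a fiber of a strong sequence.
\item \emph{Lifting.} A point of the generator at which the residue is nonzero gives one at which $\omega$ is nonzero, after a bounded number of coordinates are changed.
\end{itemize}

\subsubsection*{IV. Algebraic-geometric tools}

The induction needs to know that a form without poles on a strong fiber is constant. In bounded degree, one could compactify the fiber in projective space and use the strength of the leading forms. Here leading forms can be very degenerate even when the sequence is strong (Example~\ref{ex:leading}). We show instead that the singularities at infinity in $(\PP^1)^n$ have large codimension. It follows that strong fibers have no cohomology in small positive degrees (Theorem~\ref{thm:top}).

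\subsection{Related Work}

\paragraph{Progress on PIT.} Beecken, Mittmann and Saxena \cite{BMS13} and Gupta \cite{G14} proposed rank bounds as a route to PIT for factors of bounded degree $\delta$. This was carried out for $k=3$ and $\delta=2$ in \cite{PS21}, for $k=3$ in \cite{GOS25}, and for $\delta=2$ in \cite{GOSSS26}. We do not prove or use a rank bound. Faithful maps come from \cite{BMS13}. Their use on product gates through the Jacobian comes from \cite{ASSS16}, and logarithmic derivatives are central to \cite{DDS21}. For recent hitting sets for sums of powers, see \cite{BLMSSS26,KST26}.

\paragraph{Strength.} The strengthening process is due to Ananyan and Hochster \cite{AH20}. Its combination with general quotients is from \cite{OS24}, building on \cite{S20}. Our collapse lemma adapts a polarization argument of Draisma \cite{D19} and of Bik, Draisma and Eggermont \cite{BDE19}. Our gradient lemma is a version, for arcs, of the Taylor expansion used by Kazhdan, Lampert and Polishchuk \cite{KLP24}. Subtensors on disjoint index sets were studied by Karam \cite{K22}. The link between small gradients and vanishing cycles at infinity goes back to \cite{P95,ST95}.

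\subsection{Organization}

Section~\ref{sec:not} fixes notation and Section~\ref{sec:gen} describes the generator. Section~\ref{sec:ag} collects the geometry we need. Section~\ref{sec:strong} develops strong sequences, and Section~\ref{sec:quot} develops general quotients. Section~\ref{sec:main} proves the main results.

\section{Notations and Conventions}\label{sec:not}

Theorem~\ref{thm:faithful} involves finitely many coefficients, so we may assume that $\K$ is algebraically closed and countable. The letters $L,L'$ denote algebraically closed extensions of $\K$ of finite transcendence degree. They embed in $\C$. Varieties are irreducible and reduced. A \emph{point} of a variety over $L$ may have coordinates in any extension field $\F$ of $L$, which we enlarge freely.

For $B\subseteq[n]$ we write $x_B=(x_i)_{i\in B}$ and $\partial_B=\prod_{i\in B}\partial/\partial x_i$. We write $\wid_B(F)$ for the width of $F$ when only variables outside $B$ are counted. Two facts are used repeatedly.
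\begin{itemize}
\item $\wid_B(F)<e$ if and only if $\partial_SF=0$ for every $e$-element set $S$ disjoint from $B$.
\item If $\wid(F)\le e=|S|$, then $\partial_SF$ involves only the variables $x_S$.
\end{itemize}

On a Laurent series field $\F((\tau))$ we use the $\tau$-adic absolute value. No bound in this paper depends on $n$, on the fields, or on degrees.

\section{The Generator}\label{sec:gen}

Let $\Lambda_1,\dots,\Lambda_n\in\Q[z]$ be the Lagrange polynomials of degree $n-1$ for the nodes $1,\dots,n$.

\begin{definition}[\cite{SV15}]
The map $\SV_m:\A^{2m}\to\A^n$ is given by
$$\SV_m(y,z)=\sum_{l=1}^my_l\cdot\big(\Lambda_1(z_l),\dots,\Lambda_n(z_l)\big).$$
We write $\cG_m$ for the Zariski closure of its image.
\end{definition}

Setting $z_l=i$ adds an arbitrary multiple of the $i$-th coordinate vector. This gives the only properties of the generator that the induction uses.

\begin{remark}\label{rem:sv}
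The set $\cG_m$ is irreducible over every field and contains $0$. Changing at most $r$ coordinates of a point of $\cG_m$ gives a point of $\cG_{m+r}$.
\end{remark}

\begin{example}
The set $\cG_m$ contains every point with at most $m$ nonzero coordinates, but such points alone do not suffice. The polynomial
$$\prod_{|S|\text{ even}}\Big(1+\sum_{i\in S}x_i\Big)-\prod_{|S|\text{ odd}}\Big(1+\sum_{i\in S}x_i\Big),\qquad S\subseteq[n],$$
is nonzero, and it vanishes whenever some $x_i$ is $0$.
\end{example}

\section{Algebraic geometry}\label{sec:ag}

\subsection{An irreducibility criterion}

\begin{lemma}\label{lem:irr}
Let $Y\to S$ be a morphism of algebraic sets over an algebraically closed field, with $S$ irreducible. Suppose that every fiber is irreducible of dimension $d$, and that every component of $Y$ has dimension at least $\dim S+d$. Then $Y$ is irreducible.
\end{lemma}

\begin{proof}
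By the dimension hypothesis, each component dominates $S$ and contains the whole fiber over a general point. So any two components share a dense subset.
\end{proof}

\subsection{Logarithmic forms and residues}

Let $Z$ be a normal variety over $L$. A \emph{dlog $p$-form} on $Z$ is an integer combination of forms
$$\dlog T_1\wedge\dots\wedge\dlog T_p\in\Omega^p_{L(Z)/\K},\qquad T_i\in L(Z)^\times.$$
Differentials are taken over $\K$, not over $L$. A dlog $0$-form is an integer.

On the smooth locus of $Z$ the sheaf $\Omega^p_{Z/\K}$ is locally free of finite rank. So a form $\omega$ is regular at every smooth point outside its \emph{polar divisors}, the prime divisors along which it is not regular. We say that a point $\xi\in Z(\F)$ \emph{hits} $\omega$ if $Z$ is smooth at $\xi$, the form is regular at $\xi$, and $\xi^*\omega\ne0$ in $\Omega^p_{\F/\K}$.

Let $P$ be a prime divisor with local equation $\pi$. Writing each $T_i$ as a power of $\pi$ times a unit gives
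\begin{equation}\label{eq:log}
\omega=\dlog\pi\wedge\alpha+\beta,
\end{equation}
where $\alpha$ and $\beta$ are built from units along $P$. The residue $\Res_P\omega=\alpha|_P$ is a dlog $(p-1)$-form of the field $L(P)$. If it vanishes, then $\alpha$ lies in the ideal generated by $\pi$ and $d\pi$, and so $\omega$ is regular along $P$. Hence every polar divisor has a nonzero residue.

\begin{lemma}[Lifting through a pole]\label{lem:lift}
Let $Z\subseteq\A^n_L$ have codimension $q$, and let $P$ be a polar divisor of a dlog form $\omega$. Let $\zeta\in P(\F)$ be a smooth point of both $Z$ and $P$ that lies on no other polar divisor. Then $\Res_P\omega$ is regular at $\zeta$. If $\zeta^*\Res_P\omega\ne0$, then $\omega$ is hit by a point that differs from $\zeta$ in at most $q+1$ coordinates.
\end{lemma}

\begin{proof}
Let $\pi$ be an equation of $P$ near $\zeta$. By \eqref{eq:log}, the forms $\pi\omega$ and $d\pi\wedge\omega$ are regular along every divisor through $\zeta$, hence at $\zeta$. Choose $n-q$ of the $x_i$ that are \'etale coordinates on $Z$ at $\zeta$. For one of them, say $x_j$, the derivative $\partial\pi/\partial x_j$ is a unit. Let $D$ be the multiple of $\partial/\partial x_j$ with $D\pi=1$. Then \eqref{eq:log} holds with the contractions $\alpha=\iota_D(\pi\omega)$ and $\beta=\iota_D(d\pi\wedge\omega)$. These are regular at $\zeta$, and $\alpha|_P=\Res_P\omega$.

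Let $\xi\in Z(\F[[\tau]])$ be the arc through $\zeta$ with $\xi_j=\zeta_j+\tau$ and with the other \'etale coordinates constant. Then $\pi(\xi)$ is $\tau$ times a unit. Choose $\K$-derivations $\theta_2,\dots,\theta_p$ of $\F$ on which $\zeta^*\alpha$ is nonzero, and let them act on coefficients. Then
$$\xi^*\omega(\tau\partial_\tau,\theta_2,\dots,\theta_p)\equiv\zeta^*\alpha(\theta_2,\dots,\theta_p)\pmod\tau.$$
So $\xi$, viewed as an $\F((\tau))$-point, hits $\omega$.
\end{proof}

\begin{lemma}\label{lem:generize}
Let $Y\subseteq Z$ be a subvariety over $L$. If some point of $Y$ hits $\omega$, then so does the generic point of $Y$.
\end{lemma}

\begin{proof}
Shrink $Z$ so that it is smooth and $\omega$ is regular. Take a resolution $\widetilde Y\to Y$ and lift the point. The pullback of $\omega$ is a nonzero section of the locally free sheaf $\Omega^p_{\widetilde Y/\K}$, so it is nonzero at the generic point.
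\end{proof}

\begin{lemma}[Forms without poles]\label{lem:nopoles}
Embed $L$ in $\C$, and suppose that the smooth locus $Z^\circ$ satisfies $H^j(Z^\circ(\C),\Q)=0$ for $1\le j\le p$. Then every dlog $p$-form without polar divisors lies in $\Omega^p_{L/\K}$.
\end{lemma}

\begin{proof}
Let $\overline Z$ be a smooth compactification of $Z^\circ$ over $L$ with simple normal crossing boundary $H$. By \eqref{eq:log}, the form is a global section of the locally free sheaf $\Omega^p_{\overline Z/\K}(\log H)$. This sheaf has a filtration with quotients
$$\Omega^{p-j}_{L/\K}\otimes_L\Omega^j_{\overline Z/L}(\log H),\qquad 0\le j\le p,$$
in which $j=0$ is the subsheaf. By Deligne's theorem \cite[\S3.2]{D71}, global logarithmic $j$-forms inject into $H^j(Z^\circ(\C),\C)$. So the quotients with $j\ge1$ have no global sections. The sections for $j=0$ are $\Omega^p_{L/\K}$.
\end{proof}

\subsection{Vanishing cycles}

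For a constructible complex $\cF$ on a smooth complex variety $X$, let $\Sing(\cF)\subseteq T^*X$ be its singular support.

\begin{lemma}\label{lem:vanishing}
Let $z:X\to\C$ be a proper regular function, and let $\cF$ lie in perverse degrees $\le0$. Suppose that in each fiber of $z$, the points at which $dz\in\Sing(\cF)$ lie in a closed subset of dimension at most $r$. Then $R^jz_*\cF$ is locally constant for $j\ge r+1$.
\end{lemma}

\begin{proof}
Fix $z_0\in\C$. The complex $\phi_{z-z_0}\cF[-1]$ of vanishing cycles is supported at points where $dz\in\Sing(\cF)$, and it lies in perverse degrees $\le0$ \cite[\S8.6, \S10.3]{KaS90}. Its hypercohomology therefore vanishes in degrees above $r$. By proper base change, the map from the stalk of $R^jz_*\cF$ at $z_0$ to a nearby stalk is an isomorphism for $j\ge r+1$.
\end{proof}

We also use the following special case of Ginzburg's formula for open embeddings.

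\begin{theorem}[{\cite[Theorem 3.2]{Gi86}}]\label{thm:ginz}
Let $h$ be a regular function on $X$. Let $\Gamma$ be a smooth closed subset of $\{h\ne0\}$, and let $\cF$ be the extension by zero of $\Q_\Gamma$ to $X$. Then every covector in $\Sing(\cF)$ is a limit of covectors $\nu_i+\epsilon_i\dlog h$, where $\nu_i$ is conormal to $\Gamma$ and $\epsilon_i\to0$.
\end{theorem}

\section{Strength and Strong Sequences of Bounded Width}\label{sec:strong}

\subsection{Strength}

A tensor $T(i_1,\dots,i_e)$ has \emph{partition rank} at most $c$ if it is a sum of at most $c$ products $T'(i_\pi)T''(i_{[e]\setminus\pi})$ with $\emptyset\ne\pi\subsetneq[e]$. For $e=1$ this means $T=0$.

Fix a format and a number $q$. Let $\cV_c$ be the Zariski closure of the set of $q$-tuples of tensors having a nontrivial linear combination of partition rank at most $c$. It is defined over $\Q$. Linear maps on the $e$ factors send $\cV_c$ into the set $\cV_c$ of the new format. In format $N\times\dots\times N$ with $N=2c+q+1$, it is a proper subset. Indeed, its dimension is at most $(q-1)N^e+q+2cN^{e-1}<qN^e$.

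A \emph{frame} is a tuple $(X_1,\dots,X_e)$ of disjoint sets of variables, called its blocks. The tensor of a polynomial $F$ of width $e$ on this frame is $(\partial_{i_1}\cdots\partial_{i_e}F)_{i_j\in X_j}$. We regard it as a tensor over the field of rational functions. Its entries involve only the variables of the frame.

\begin{definition}[Strong sequences]
A sequence $v=(v_1,\dots,v_t)$ of nonconstant polynomials is \emph{$c$-strong} if the following holds for each $e$ that occurs as the width of some $v_b$. There are $c+1$ frames, no two sharing a variable, on each of which the tensors of the $v_b$ of width $e$ form a tuple outside $\cV_c$. A \emph{witness} is a set of variables containing all these frames, for all $e$.
\end{definition}

\begin{remark}\label{rem:strong}
A $c$-strong sequence stays $c$-strong if we extend the field, add constants, or substitute values for variables outside a witness. If we substitute values for any $r\le c$ variables, it stays $(c-r)$-strong. The empty sequence is $c$-strong for all $c$.
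\end{remark}

\begin{example}\label{ex:leading}
Let $u_e=\sum_i\gamma_{ie}x_i^e$ with general coefficients, and let $v=\sum_{e=1}^Du_e^2$. Then $v$ has width $2$, and it is $c$-strong once $D$ and $n$ are large. Its part of highest degree is the square $u_D^2$.
\end{example}

\subsection{Collapse and strengthening}

\begin{lemma}[Collapse]\label{lem:collapse}
For all $c,\sigma$ there is $h$ with the following property. Let $v$ consist of at most $\sigma$ nonconstant polynomials of width at most $\sigma$, with coefficients in a domain $A\supseteq\Q$. Then one of the following holds.
\begin{enumerate}
\item The sequence $v$ is $c$-strong, with a witness of at most $h$ variables.
\item There are an index $b_0$, a set $B$ of at most $h$ variables, a nonzero $\lambda\in A[x_B]$, and at most $h$ polynomials $g_i\in A[x]$ with $\wid_B(g_i)<\wid(v_{b_0})$, such that
$$\lambda v_{b_0}\in A[x_B]\big[\{g_i\},\{v_b\}_{b\ne b_0}\big].$$
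\end{enumerate}
\end{lemma}

\begin{proof}
Fix a width $e$, shared by $q\ge1$ of the $v_b$, and put $N=2c+q+1$. Fix a nonzero rational polynomial $Q_0$ that vanishes on $\cV_c$ in format $N\times\dots\times N$, and let $d$ be its degree. Choose a maximal family of disjoint frames, with blocks of size $N+d$, on which the tuple of tensors lies outside $\cV_c$. If for every $e$ this family has more than $c$ members, then (1) holds. Otherwise fix $e$ for which it has at most $c$ members, and let $B_1$ be the set of their variables.

If fewer than $e(N+d)$ variables lie outside $B_1$, then (2) holds with $B=[n]$. So assume that there are at least that many. From now on $b$ ranges over the indices with $\wid(v_b)=e$.

Take a frame disjoint from $B_1$ and rational vectors $y_{j,1},\dots,y_{j,N}$ supported on its $j$-th block. The directional derivatives $\partial_{y_{1,r_1}}\cdots\partial_{y_{e,r_e}}v_b$ form a tuple of tensors of format $N\times\dots\times N$. Call a polynomial an \emph{identity at size $N'$} if it vanishes on all tuples obtained in this way from blocks of size $N'$.

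By maximality, $Q_0$ is an identity at size $N+d$. Choose $Q_1,\dots,Q_d$ such that each is a partial derivative of the previous one and $Q_d$ is a nonzero constant. Then $Q_d$ is not an identity at size $N$. So for some $l$, the polynomial $Q_l$ is an identity at size $N+d-l$, while $Q_{l+1}$ is not one at size $N+d-l-1$. Fix a frame and vectors on which $Q_{l+1}$ is nonzero. Let $B$ consist of $B_1$ and the variables of this frame. After relabeling, $Q_{l+1}$ is the derivative of $Q_l$ with respect to the entry $(b_0;1,\dots,1)$.

Let $i_1,\dots,i_e$ be distinct indices outside $B$, and let $S$ be the set they form. Add $i_j$ to the $j$-th block, and add $s_j$ times the $i_j$-th coordinate vector to $y_{j,1}$. Since $Q_l$ is an identity at this size, it vanishes for all $s_1,\dots,s_e$. Its coefficient of $s_1\cdots s_e$ gives
\begin{equation}\label{eq:polar}
\sum_b\lambda_b\,\partial_Sv_b+\sum_\rho\gamma_\rho\prod_{\pi\in\Pi_\rho}\partial_{i_\pi}g_{\rho,\pi}=0.
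\end{equation}
Here $\lambda_b,\gamma_\rho\in A[x_B]$ are values of derivatives of $Q_l$, and $\lambda_{b_0}\ne0$. Each $\Pi_\rho$ is a partition of $[e]$ into at least two parts. Each $g_{\rho,\pi}$ is obtained from some $v_b$ by differentiating along one vector in each block $j\notin\pi$, so $\wid_B(g_{\rho,\pi})\le|\pi|<e$. These data do not depend on $i_1,\dots,i_e$, and the number of terms is bounded in terms of $c$ and $\sigma$.

Sum \eqref{eq:polar} over all orderings of $S$. By the Leibniz rule and the bounds on the widths, the result is $\partial_Sg=0$, where
$$g=e!\sum_b\lambda_bv_b+\sum_\rho\gamma_\rho\prod_{\pi\in\Pi_\rho}|\pi|!\,g_{\rho,\pi}.$$
This holds for every $S$, so $\wid_B(g)<e$. Now (2) holds with $\lambda=\lambda_{b_0}$ and the polynomials $g$ and $g_{\rho,\pi}$.
\end{proof}

We will need to strengthen at a given point, whose coordinates may satisfy relations.

\begin{lemma}[Strengthening]\label{lem:strengthen}
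For every $w$ and every function $c:\N\to\N$ there is $r$ with the following property. Let $G$ be a tuple of at most $w$ polynomials over $L$ of width at most $w$. Let $\xi$ be a point of $\A^n$ with $\trdeg_LL(\xi)\ge n-w$. Then there are $B\subseteq[n]$ and $v_1,\dots,v_t\in L[x]$ such that, writing $\overline F$ for the result of substituting $x_B=\xi_B$ in $F$:
\begin{enumerate}
\item $|B|+t\le r$, and $\wid(v_b)\le r$ and $\wid(\overline v_b)\le w$ for all $b$;
\item $\overline v$ is $c(\sigma)$-strong for $\sigma=\max(w,|B|+t)$, with a witness of at most $r$ variables;
\item $\overline G_i\in L(\xi_B)[\overline v]$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $B=\emptyset$ and $\overline v=G$. We keep the coefficients of $\overline v$ in $A=L[\xi_B]$ and discard constant members whenever they occur. Apply Lemma~\ref{lem:collapse} with strength $c(\sigma)$, and stop if its first case holds. Otherwise it gives a set $B^+$ disjoint from $B$, together with $b_0$, $\lambda$ and the $g_i$. Add $B^+$ to $B$ and substitute the new coordinates of $\xi$. If $\lambda(\xi_{B^+})\ne0$, also replace $\overline v_{b_0}$ by the $g_i$. Property (3) is preserved in both cases.

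Let $\kappa=n-|B|-\trdeg_{L(\xi_B)}L(\xi)$, and let $t_e$ count the members of $\overline v$ of width $e$. Initially $\kappa\le w$, and $\kappa$ never increases. If $\lambda(\xi_{B^+})=0$, then $\xi_{B^+}$ is algebraically dependent over the old field $L(\xi_B)$, and $\kappa$ drops. Otherwise $(t_w,\dots,t_1)$ drops lexicographically. So $(\kappa,t_w,\dots,t_1)$ drops at each step. A step increases $|B|+t$ by an amount bounded in terms of its current value, $w$ and $c$. By induction along the lexicographic well-ordering, the final size is bounded in terms of $w$ and $c$.

Finally, lift the coefficients of $\overline v$ from $L[\xi_B]$ to $L[x_B]$. The lifts have width at most $w+|B|$.
\end{proof}

\subsection{The topology of strong fibers}

The next lemma says that a strong sequence cannot be nearly singular along a family of small codimension, even at infinity.

\begin{lemma}[Gradient lemma]\label{lem:gradient}
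Let $v_1,\dots,v_t\in\C[x]$ be listed by non-decreasing width, with $t\le\sigma$ and all widths at most $\sigma$. Suppose that $v$ is $c$-strong with $c\ge(\sigma+s)2^\sigma$. Let $J\subseteq[n]$ omit $s$ indices, and let $\F=\overline{\C(x_J)}$. Then there are no $a\le t$, $\xi\in\F((\tau))^n$ and $\mu\in\F((\tau))^a$ such that $\xi_j=x_j$ for $j\in J$, $|\mu_a|=1$, and $f=\sum_{b\le a}\mu_bv_b$ satisfies
$$\max(1,|\xi_l|)\cdot|\partial_lf(\xi)|<1\qquad\text{for all }l\in[n].$$
\end{lemma}

\begin{proof}
Suppose they exist. For $j\in J$, extend $\partial/\partial x_j$ to $\F$ and let it act on the coefficients of Laurent series. This gives commuting derivations $D_j$ that do not increase absolute values. Call a series \emph{small} if its absolute value is less than $1$.

Let $e=\wid(v_a)$. Since $s\le c$, one of the $c+1$ frames for width $e$ lies inside $J$. Let $(i_1,\dots,i_e)$ range over this frame, and write $S=\{i_1,\dots,i_e\}$. By the chain rule,
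$$\sum_b\mu_bD_{i_1}\big(v_b(\xi)\big)=\partial_{i_1}f(\xi)+\sum_{l\notin J}\partial_lf(\xi)\,D_{i_1}\xi_l,$$
which is small. Apply $D_{i_2}\cdots D_{i_e}$. The terms in which some derivation falls on a $\mu_b$ form a tensor of partition rank at most $t2^e$. So the tensor $\sum_b\mu_bD_S(v_b(\xi))$ is small up to a tensor of that rank.

Now expand $D_S(v_b(\xi))$ by the chain rule, sum over $b$ with weights $\mu_b$, and sort the terms into three groups.
\begin{itemize}
\item The terms that differentiate only coordinates in $J$ give $\sum_b\mu_b\partial_Sv_b(\xi)$.
\item The terms $\partial_lf(\xi)D_S\xi_l$ with $l\notin J$ are small.
\item Every other term has a factor $D_{i_\pi}\xi_l$ with $l\notin J$ and $\emptyset\ne\pi\subsetneq[e]$, and its cofactor depends only on the remaining indices. Grouping by $(\pi,l)$, these terms have total partition rank at most $s2^e$.
\end{itemize}
So $\sum_b\mu_b\partial_Sv_b(\xi)$ is a small tensor plus a tensor of partition rank at most $c$.

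Only the $v_b$ of width $e$ contribute to this sum, and for them $\partial_Sv_b(\xi)=\partial_Sv_b\in\C[x_J]$. Among these, choose $b_0$ with $|\mu_{b_0}|$ largest, so that $|\mu_{b_0}|\ge1$. A small change to the tensor of $v_{b_0}$ then puts the tuple in $\cV_c$. Reducing modulo $\tau$ shows that the tuple itself lies in $\cV_c$, a contradiction.
\end{proof}

\begin{theorem}[Strong fibers]\label{thm:top}
For $\sigma,p\ge1$ put $s=2\sigma+p+2$ and $c_0(\sigma,p)=(\sigma+s)2^\sigma$. Let $v$ be a $c_0(\sigma,p)$-strong sequence of $t\le\sigma$ polynomials of width at most $\sigma$, over an algebraically closed field of characteristic $0$. Then every scheme-theoretic fiber $E$ of $v:\A^n\to\A^t$ is a normal variety of dimension $n-t$. Over $\C$, its smooth locus satisfies $H^j(E^\circ,\Q)=0$ for $1\le j\le p$.
\end{theorem}

\begin{proof}
The case $t=0$ is trivial. By the Lefschetz principle we may work over $\C$. We may also assume that $E=\{v=0\}$ and that the widths are non-decreasing.

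\emph{Step 1: the singular set, including infinity.} Fix $a\le t$ and $I\subseteq[n]$. For $\xi\in\C^n$ and $\mu\in\C^a$, put $f=\sum_{b\le a}\mu_bv_b$. Define $\eta_l=\xi_l\,\partial_lf(\xi)$ for $l\in I$, and $\eta_l=\partial_lf(\xi)$ for $l\notin I$. Let $\Sigma_{a,I}$ be the set of $y\in(\PP^1)^n$ whose infinite coordinates are exactly those in $I$, and such that $(y,1,0)$ lies in the closure of the image of
$$(\xi,\mu)\longmapsto(\xi,\mu_a,\eta)\in(\PP^1)^n\times\C\times\C^n.$$

We claim that $\dim\Sigma_{a,I}<n-s$. If not, some $n-s$ coordinates $x_J$ are algebraically independent on a component of $\Sigma_{a,I}$. Pass to the fiber over the generic value of $x_J$, over $\F=\overline{\C(x_J)}$. Closure commutes with this flat base change. A point in the closure of the image of a morphism is the limit of the image of an $\F((\tau))$-point. Such a point $(\xi,\mu)$ contradicts Lemma~\ref{lem:gradient}, which proves the claim.

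The set $\Sigma_0\subseteq\C^n$ where the Jacobian of $v$ has rank less than $t$ lies in $\bigcup_a\Sigma_{a,\emptyset}$. So $\dim\Sigma_0<n-s$. Hence each $E_a=\{v_1=\dots=v_a=0\}$ is either empty or a complete intersection of pure dimension $n-a$. It is smooth outside $\Sigma_0$, so it is reduced and normal by Serre's criterion.

\emph{Step 2: adding one equation.} Let $U=E_{a-1}$ and $d=n-a+1$. Embed $U$ in $(\PP^1)^n\times\C$ as the graph of $v_a$, and let $z$ be the last coordinate. Let $\cF$ be the extension by zero of $\Q_U[d]$. It lies in perverse degrees $\le0$, and $Rz_*\cF=R(v_a|_U)_!\Q[d]$.

Suppose that $dz\in\Sing(\cF)$ at a point $(y,z_0)$ with $y\notin\overline{\Sigma_0}$. Let $I$ be the set of infinite coordinates of $y$. Near this point, use the coordinates $1/x_l$ for $l\in I$ and $x_l$ for $l\notin I$, and put $h=\prod_{l\in I}1/x_l$. By Theorem~\ref{thm:ginz}, $dz$ is a limit of covectors
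$$\mu_a\,dz-\sum_{b\le a}\mu_b\,dv_b+\epsilon\dlog h,\qquad\epsilon\to0,$$
at points $\xi\to y$. Comparing coefficients gives $\mu_a\to1$, and $\partial_lf(\xi)\to0$ for $l\notin I$. For $l\in I$ it gives $\xi_l^2\partial_lf(\xi)+\epsilon\xi_l\to0$, so $\xi_l\partial_lf(\xi)\to0$. Thus $y\in\Sigma_{a,I}$.

By Step 1, Lemma~\ref{lem:vanishing} applies with $r=n-s$. Since $d\le n$, the sheaf $R^j(v_a|_U)_!\Q$ is locally constant on $\C$, hence constant, for all $j\ge2n-s+1$. Its stalk at $0$ is $H^j_c(E_a)$. A constant sheaf on $\C$ has compactly supported cohomology only in degree $2$. So the Leray spectral sequence gives
$$H^j_c(E_a)\cong H_c^{j+2}(E_{a-1})\qquad\text{for }j\ge2n-s+1.$$

\emph{Step 3: conclusion.} By induction, $H^j_c(E)\cong H_c^{j+2t}(\C^n)$ for $j\ge2n-s+1$. Removing $\Sigma_0$ from $E$ does not change these groups, and $E^\circ=E\setminus\Sigma_0$. The range of $j$ includes $2(n-t)-p,\dots,2(n-t)$. By Poincar\'e duality, $H^0(E^\circ)=\Q$ and $H^j(E^\circ)=0$ for $1\le j\le p$. In particular $E$ is nonempty and irreducible.
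\end{proof}

\section{General Quotients}\label{sec:quot}

\begin{definition}[Strong fibers]
A \emph{$c$-strong fiber} over $L$ is a set
$$E=\{x_B=\beta,\ v=\alpha\}\subseteq\A^n_L,$$
where $\alpha,\beta$ have entries in $L$, and $v=(v_1,\dots,v_t)$ is a $c$-strong sequence in the variables outside $B$. It has \emph{size at most $\sigma$} if $|B|+t\le\sigma$ and $\wid(v_b)\le\sigma$ for all $b$. We always assume $c\ge c_0(\sigma,1)$, so $E$ is a normal variety.
\end{definition}

The singular locus of $E$ is cut out by the $t\times t$ minors of the Jacobian of $v$. These minors are $\sigma^2$-bounded.

\begin{lemma}[General quotient]\label{lem:quot}
Let $Z\subseteq\A^n_L$ be a variety with generic point $\xi$. Suppose that $Z$ is a component of the common zero set of some elements of $L[G]$, for a tuple $G$. Apply Lemma~\ref{lem:strengthen} to $G$ and $\xi$ with a function $c\ge c_0(\cdot,1)$. Put
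$$V=(x_B,v),\qquad L'=\overline{L(V(\xi))},\qquad E'=\{V=V(\xi)\}\subseteq\A^n_{L'}.$$
Then $E'$ is a strong fiber on which $G$ equals $G(\xi)$, and $E'$ lies in $Z$. Its function field is algebraic over $L(Z)$, and its smooth points are smooth points of $Z$.
\end{lemma}

\begin{proof}
The first two claims are parts (2) and (3) of Lemma~\ref{lem:strengthen}. The closure of $E'$ over $L$ is irreducible, contains $\xi$, and lies in the given zero set. So it equals $Z$. Hence $E'$, being reduced, is the scheme-theoretic fiber of $V|_Z$ over the geometric generic point of $V(Z)$. The map $E'\to Z$ is therefore a localization followed by an algebraic extension of scalars. It is flat, so regularity descends along it.
\end{proof}

We call $E'$ a \emph{general quotient} of $Z$.

\subsection{General points in the generator}

A point of $E$ is \emph{$u$-generic} if every $u$-bounded polynomial over $L$ that vanishes at it vanishes on all of $E$.

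\begin{proposition}\label{prop:generic}
For all $\sigma,u$ there is $m_0$ with the following property. Let $E$ be a strong fiber of size at most $\sigma$ with witness $X$, and let $m\ge m_0$. Then there is a variety $Y$ over $L$ with
$$E\cap\cG_m\subseteq Y\subseteq E\cap\cG_{m+\sigma+|X|}$$
whose generic point is $u$-generic in $E$.
\end{proposition}

\begin{proof}
Let $S$ be the closure of the projection of $\cG_m$ to the coordinates outside $B\cup X$. Let $Y$ be the set of points of $E$ that project into $S$. The inclusions follow from Remark~\ref{rem:sv}. By Remark~\ref{rem:strong} and Theorem~\ref{thm:top}, every fiber of $Y\to S$ is irreducible of dimension $|X|-t$. Also $Y$ is cut out by $t$ equations in $S\times\A^X$. So $Y$ is irreducible by Lemma~\ref{lem:irr}.

Let $R(G)$ be $u$-bounded and nonzero at the generic point $\xi$ of $E$. Form a general quotient $E'$ of $E$ using $G$ together with the equations of $E$, with the function $c_0(\cdot,1)$. Let $B'$ be its set of fixed coordinates and $X'$ its witness. Then $|B'|+|X'|\le m_0$ for some $m_0=m_0(\sigma,u)$.

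Set the variables outside $B'\cup X'$ to zero. By Remark~\ref{rem:strong} and Theorem~\ref{thm:top}, the resulting slice of $E'$ is nonempty. Any point of it lies in $E\cap\cG_{m_0}\subseteq Y$, and there $R(G)=R(G(\xi))\ne0$. So $R(G)$ does not vanish on $Y$.
\end{proof}

\begin{corollary}\label{cor:upgrade}
If a dlog form on $E$ is hit by a point of $\cG_m$ with $m\ge m_0(\sigma,u)$, then it is hit by a $u$-generic point of $E$ lying in $\cG_{m+\sigma+|X|}$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:generize} to $Y$.
\end{proof}

\subsection{General quotients and divisors}

A prime divisor $P\subset E$ is \emph{$w$-detected} if some $w$-bounded polynomial vanishes on $P$ but not on $E$. One such polynomial may vanish on many divisors. To take a residue we must separate one divisor from the others by bounded polynomials.

Let $w_1=w_1(\sigma,w)$ be the bound $r$ of Lemma~\ref{lem:strengthen} for the parameter $\sigma+w$ and the function $c_0(\cdot,1)$. Call $P$ \emph{thin} if some polynomial in at most $w_1$ variables vanishes on $P$ but not on $E$.

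\begin{proposition}[Separation]\label{prop:sep}
Let $E$ be a $(c_0(\sigma,1)+w_1)$-strong fiber of size at most $\sigma$. Let $P\ne P'$ be prime divisors, with $P'$ $w$-detected. If $P'$ is thin or $P$ is not thin, then some $w_1$-bounded polynomial vanishes on $P'$ but not on $P$.
\end{proposition}

\begin{proof}
Suppose first that $P'$ is thin. After substituting the fixed coordinates of $E$ and passing to a factor, we get an irreducible polynomial $R$ in at most $w_1$ of the other variables that vanishes on $P'$. By Remark~\ref{rem:strong} and Theorem~\ref{thm:top}, the projection of $E$ to these variables has irreducible fibers of constant dimension. By Lemma~\ref{lem:irr}, $E\cap\{R=0\}$ is an irreducible divisor. It equals $P'$, so $R$ does not vanish on $P$.

Now suppose that $P$ is not thin. Let $R'(G')$ detect $P'$. Apply Lemma~\ref{lem:strengthen} at the generic point $\xi$ of $E$ to the tuple formed by $G'$ and the equations of $E$, with the function $c_0(\cdot,1)$. We obtain a set $B'$ and a sequence $v'$. Put $V=(x_{B'},v')$. Every polynomial in $V$ is $w_1$-bounded. So it suffices to rule out that $V(P)$ lies in the closure $Y$ of $V(P')$. Assume that it does.

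Since $P$ is not thin, the coordinates $x_{B'}$ satisfy the same relations on $P$ as on $E$. So we may choose a generic point $\zeta$ of $P$ with $\zeta_{B'}=\xi_{B'}$. As $V(\zeta)\in Y$, the point $\xi_{B'}$ is a generic point of the projection of $Y$. Work over $L_1=\overline{L(\xi_{B'})}$. Let $Y_0$ be a component of the fiber of $Y$ over $\xi_{B'}$ that contains $V(\zeta)$. The generic point of $Y_0$ is generic in $Y$ over $L$, so it equals $V(\zeta')$ for a generic point $\zeta'$ of $P'$.

The set $W=V^{-1}(Y_0)$ is irreducible, by Theorem~\ref{thm:top} and Lemma~\ref{lem:irr}. It contains $\zeta$ and $\zeta'$. On $\{x_{B'}=\xi_{B'}\}$, the equations of $E$ and the polynomial $R'(G')$ are polynomials in $v'$ over $L_1$. They vanish at $\zeta'$, hence on $Y_0$, hence on $W$. So the closure of $W$ over $L$ is a proper subvariety of $E$ that contains $P'$, and it must equal $P'$. Thus $\zeta\in P'$, contradicting $P\ne P'$.
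\end{proof}

\section{Main Result}\label{sec:main}

\subsection{The inductive statement}

For $p\ge0$ and $w\ge1$, define
$$c_{p,w}(\sigma)=c_0(\sigma,p+1)+w_1(\sigma,w).$$

\begin{proposition}\label{prop:main}
For all $p,w,\sigma,h$ there is $m$ with the following property. Let $E$ be a $c_{p,w}(\sigma)$-strong fiber over $L$, of size at most $\sigma$ and with a witness of at most $h$ variables. Let $\omega\neq0$ be a dlog $p$-form on $E$ whose polar divisors are all $w$-detected. Then $\omega$ is hit by a point of $E\cap\cG_m$.
\end{proposition}

\begin{proof}
We use induction on $p$.

Suppose that $\omega$ has no polar divisor, as is always the case for $p=0$. By Theorem~\ref{thm:top} and Lemma~\ref{lem:nopoles}, $\omega\in\Omega^p_{L/\K}$. So every smooth point of $E$ hits $\omega$. Proposition~\ref{prop:generic} with $u=\sigma^2$ provides a smooth point in $\cG_m$, for an $m$ depending only on $\sigma$ and $h$.

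Now suppose that $\omega$ has a polar divisor.

\emph{Choice of a pole.} If some polar divisor is not thin, let $P$ be such a divisor. Otherwise let $P$ be any polar divisor. Put $w'=\max(w_1(\sigma,w),\sigma^2)$. In both cases Proposition~\ref{prop:sep} applies to every other polar divisor $P'$. It gives a $w'$-bounded polynomial that vanishes on $P'$ but not on $P$. Since $E$ is normal, some Jacobian minor does not vanish on $P$ either. Let $\mathcal R$ consist of all these polynomials and this minor. Then:
\begin{itemize}
\item[$(*)$] Each member of $\mathcal R$ is $w'$-bounded and nonzero on $P$. A point of $P$ at which no member of $\mathcal R$ vanishes is a smooth point of $E$ and lies on no other polar divisor.
\end{itemize}

\emph{General quotient.} Let $R(G)$ detect $P$. Then $P$ is a component of the zero set of $R(G)$ and the equations of $E$. Apply Lemma~\ref{lem:quot} to $P$ with the function $c_{p-1,w'}$. We obtain a strong fiber $E'$ over a field $L'$, whose size and witness are bounded in terms of $p,w,\sigma$. The function field of $E'$ is algebraic over $L(P)$. So $\Res_P\omega$ pulls back to a nonzero dlog $(p-1)$-form $\omega'$ on $E'$, and no member of $\mathcal R$ vanishes on $E'$.

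Smooth points of $E'$ are smooth points of $P$. By $(*)$ and Lemma~\ref{lem:lift}, $\omega'$ is regular at each smooth point of $E'$ at which no member of $\mathcal R$ vanishes. Since $E'$ is normal, every polar divisor of $\omega'$ therefore lies in the zero set of a member of $\mathcal R$. So all polar divisors of $\omega'$ are $w'$-detected.

\emph{Lifting.} By induction and Corollary~\ref{cor:upgrade}, $\omega'$ is hit by a $w'$-generic point $\zeta$ of $E'$ that lies in $\cG_{m'}$, where $m'$ is bounded in terms of $p,w,\sigma$. No member of $\mathcal R$ vanishes at $\zeta$. So $\zeta$ satisfies the hypotheses of Lemma~\ref{lem:lift} for $P\subset E$, and $\zeta^*\Res_P\omega\ne0$. That lemma gives a point that hits $\omega$ and differs from $\zeta$ in at most $\sigma+1$ coordinates. By Remark~\ref{rem:sv}, this point lies in $\cG_{m'+\sigma+1}$.
\end{proof}

\subsection{Proof of the main theorems}

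\begin{proof}[Proof of Theorem~\ref{thm:faithful}]
The space $E=\A^n_\K$ is a strong fiber of size at most $1$, defined by the empty sequence. Since the $T_i$ are algebraically independent, $\omega=\dlog T_1\wedge\dots\wedge\dlog T_k$ is nonzero. Each polar divisor of $\omega$ lies in the zero set of one of the $\delta$-bounded factors, so it is $\delta$-detected.

By Proposition~\ref{prop:main} and Corollary~\ref{cor:upgrade}, $\omega$ is hit by a $\delta$-generic point $\xi\in\cG_m$, where $m$ depends only on $k$ and $\delta$. No factor vanishes at $\xi$, so
$$\dlog T_1(\xi)\wedge\dots\wedge\dlog T_k(\xi)=\xi^*\omega\ne0.$$
Hence $T_1(\xi),\dots,T_k(\xi)$ are algebraically independent over $\K$. A polynomial relation among the $T_i\circ\SV_m$ would hold on all of $\cG_m$, and in particular at $\xi$. So there is none.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank} and Theorem~\ref{thm:pit}]
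The sets $\cG_m$ increase with $m$. So we may choose $m=m(k,\delta)$ such that Theorem~\ref{thm:faithful} holds for every number of products up to $k$.

Let $A=\K[T_1,\dots,T_s]$, and apply the theorem to a transcendence basis chosen among the $T_i$. It shows that composition with $\SV_m$ maps $A$ onto a domain of the same transcendence degree. A nonzero prime ideal of $A$ has a quotient of smaller transcendence degree, so this map is injective (compare \cite{BMS13}).

Thus if $F=C(T_1,\dots,T_s)$ is nonzero and has degree at most $\Delta$, then $F\circ\SV_m$ is a nonzero polynomial in $2m$ variables of degree at most $n\Delta$. It does not vanish on the grid $\{0,1,\dots,n\Delta\}^{2m}$. So the image of this grid under $\SV_m$ is a hitting set. Its points are rational, have polynomial bit length, and can be listed in polynomial time for fixed $m$. This proves Corollary~\ref{cor:rank}.

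A polynomial of width at most $\delta$ is $\delta$-bounded. So Theorem~\ref{thm:pit} is the case $s=k$ and $C=T_1+\dots+T_k$.
\end{proof}

\end{document}
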